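\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{The dual Minkowski theorem via balanced cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

We give a sharp lower bound for the number of interior lattice points of any convex body around the origin, in terms of the slice of its cone in the Sasaki--Einstein direction. Together with the recently announced Mahler inequality, this proves the conjecture of \'Alvarez Paiva, Balacheff and Tzanev in every dimension: if the origin is the only interior lattice point of $K\subset\R^n$, then $\vol(K^\circ)\ge (n+1)/n!$. The proof uses the Ohsawa--Takegoshi theorem and P\'olya's urn.

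\section{Introduction}

Let $K\subset\R^n$ be a convex body with the origin in its interior. We write
$$k=\#(\inte K\cap\Z^n),\qquad A_t=tK\cap\Z^n\quad(t>0),$$
and $K^\circ$ for the polar body. When $K$ is a lattice polytope, $\#A_t$ is its Ehrhart polynomial for integers $t$. We are interested in sharp comparisons between these counts and volumes.

When $K$ is \emph{balanced}, that is, its center of mass is the origin, Ehrhart conjectured that $k=1$ implies $\vol(K)\le (n+1)^n/n!$. The extremal body is
$$S_n=(n+1)\conv(0,e_1,\dots,e_n)-(1,\dots,1).$$
Berman and Berndtsson \cite{BB} proved this for reflexive polytopes using K\"ahler--Einstein metrics. The general case was proved by OpenAI \cite{OAI1}. Liu \cite{Liu} showed that equality holds only if $K\cong S_n$, where $\cong$ is equivalence under $GL_n(\Z)$.

Without the balancing hypothesis, $\vol(K)$ and $\#A_1$ can be arbitrarily large while $k=1$. Leung and Ma \cite{LM} proposed a way around this for polytopes: pass to the cone over $K$, and turn the cutting hyperplane to the direction of the Sasaki--Einstein Reeb vector. From Yau's Chern number inequality they then estimated the third coefficient in the asymptotic expansion of the lattice point count. We show that the same rotation gives sharp, non-asymptotic inequalities for all convex bodies.

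Let $C\subset\R^n\times\R$ be the cone over $K\times\{1\}$. Call an affine function $y$ on $\R^n$ \emph{normalized} if $y(0)=1$. A normalized $y$ which is positive on $K$ defines a hyperplane through $(0,1)$, and the slice of $C$ by this hyperplane projects onto
$$K_y=\{x/y(x): x\in K\}.$$
A unique such function $y_c$ minimizes $\vol(K_y)$. The body $K_c=K_{y_c}$ is balanced, and it equals $K$ when $K$ is balanced (see the appendix). We measure the imbalance of $K$ by
$$a(K)=1+\min\{c>0: -K\subset cK\}.$$
For real $x\ge0$ put $B(x)=\binom{n+x}{n}=(x+1)\cdots(x+n)/n!$.

\begin{mtheorem}\label{main1}
Let $K\subset\R^n$ be any convex body with $0\in\inte K$.

\textup{(i)} We have
$$\vol(K_c)\le \frac{k\,(n+1)^{n+1}}{n!\,\max\{n+1,\,a(K)\}}.$$
If $k=1$, then $\vol(K_c)=(n+1)^n/n!$ if and only if $K\cong S_n$.

\textup{(ii)} Let $t>0$ be real. Let $y$ be normalized and positive on $A_t$, with $\sum_{m\in A_t}y(m)^{-n-1}m=0$. Then
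$$\sum_{m\in A_t}y(m)^{-n}\le k\,B\big((n+1)t\big).$$
Such a $y$ exists whenever $0$ is interior to $\conv A_t$.
\end{mtheorem}

The rotation does not preserve the lattice, so (i) is not Ehrhart's inequality for $K_c$. On the other hand, it only translates the polar body. This leads to our second result.

\'Alvarez Paiva, Balacheff and Tzanev \cite{ABT} conjectured a dual form of Minkowski's theorem: $k=1$ implies $\vol(K^\circ)\ge(n+1)/n!$, with no assumption on the position of the origin. They proved it for $n=2$, and up to an exponential factor in general. Mahler's inequality and Ehrhart's inequality together give it only for balanced $K$. Using Mahler's inequality from the preprint \cite{OAI2} (Theorem \ref{mahler} below), we obtain the conjecture in a stronger form.

\begin{mtheorem}\label{main2}
For every convex body $K\subset\R^n$ with $0\in\inte K$,
$$n!\,\vol(K^\circ)\ \ge\ \frac{\max\{n+1,\,a(K)\}}{k}.$$
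In particular, if $k=1$ then $\vol(K^\circ)\ge(n+1)/n!$, with equality if and only if $K\cong S_n$.
\end{mtheorem}

\begin{remark}
Main Theorem \ref{main2} depends on \cite{OAI2}. The inequalities of Main Theorem \ref{main1} depend on no recent preprint, and the equality statements use \cite{Liu}. For every $n$ and $k$, some simplex attains equality in both Main Theorem \ref{main1}(i) and Main Theorem \ref{main2} (Example \ref{ex}).
\end{remark}

\begin{remark}
Part (ii) is an equality for $K=S_n$ and integers $t$. If the points of $A_t$ sum to zero, it reads $\#A_t\le k\,B((n+1)t)$. For $k=1$ and integers $t$, this is the bound that Berg and Henk \cite{BH} conjectured for balanced bodies. Our balancing condition is discrete, and we do not prove their conjecture.
\end{remark}

\begin{remark}
For simplices, (i) is a lemma of Pikhurko \cite[Lemma 5]{Pik}. For reflexive $K$, the bound with $n+1$ is a toric case of the inequality $\widehat{\vol}\le d^{\,d-1}\mathrm{mld}$ for $d$-dimensional klt singularities. To our knowledge that inequality was asked for by Li and Zhou and recently proved by J.~Han; see also \cite{MS}. Measuring Laurent polynomials by their vanishing order at a point of the torus is the idea of \cite{OAI1}, following Fujita \cite{Fuj}. Lyu and Zhang \cite{LZ} used vanishing orders to count sections on K-semistable Fano manifolds. The new steps here are the monotonicity properties in Proposition \ref{label} and their use in \S\ref{urn} and \S\ref{asym}.
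\end{remark}

We prove Main Theorem \ref{main1} in \S2, assuming a statement about labelling lattice points, which is established in \S3. Polar volumes are treated in \S4. There we also show that the symmetric Mahler inequality implies the conjectures of Eggleston and Makai.

\section{Proof of the first theorem}

Let $\N=\{0,1,2,\dots\}$ and $I=\{1,\dots,k\}\times\N^n$. We put $|(j,\alpha)|=\alpha_1+\dots+\alpha_n$, and write $(j,\alpha)\le(j',\alpha')$ if $j=j'$ and $\alpha\le\alpha'$ coordinatewise. A subset of $I$ is a \emph{down-set} if it contains everything below each of its elements. A linear function on $\R^n$ is \emph{generic} if it is injective on $\Z^n$. Generic functions are dense.

\begin{proposition}\label{label}
Let $s$ be a generic linear function. There are injective maps $\lambda_t:A_t\to I$, for real $t>0$, and a linear function $\ell$ on $\R^n$, with the following properties.
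\begin{enumerate}
\item[(a)] The image of $\lambda_t$ is a down-set, and $\lambda_t(m)\le\lambda_t(m')$ implies $s(m)\ge s(m')$.
\item[(b)] If $m\in A_t$ and $v\in A_Q$, then $\lambda_t(m)=\lambda_{t+Q}(m')$ for some $m'\in A_{t+Q}$ with $s(m')\ge s(m+v)$.
\item[(c)] $|\lambda_t(m)|\le nt+\ell(m)$ for all $t>0$ and $m\in A_t$.
\end{enumerate}
\end{proposition}

The balanced case shows how this is used. If $K$ is balanced, the average of $\ell$ over $A_t$ is $o(t)$. By (c), the average of $|\lambda_t|$ is at most $nt+o(t)$. But $N$ distinct elements of $I$ have average size at least $(1-o(1))\frac{n}{n+1}(n!N/k)^{1/n}$ as $N\to\infty$. Hence $\vol(K)\le k(n+1)^n/n!$, which is Ehrhart's inequality when $k=1$.

In general the points of $A_t$ must be weighted to have barycenter zero. Property (a) lets us choose $s$ so that the heavier points receive the larger labels. This is what keeps the constant sharp.

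\subsection{The weighted count}\label{urn}
We prove (ii). If $0\in\inte\conv A_t$, the normalized functions positive on $A_t$ form a bounded open polytope. The sum $\sum y(m)^{-n}$ tends to infinity at its boundary, and a minimizer satisfies the condition in (ii).

Now let $y$ be as in (ii). Since $y$ is normalized, the condition gives
$$\Sigma:=\sum_{m\in A_t}y(m)^{-n}=\sum_{m\in A_t}y(m)^{-n-1}.$$
So $w(m)=y(m)^{-n-1}/\Sigma$ is a probability distribution on $A_t$ with barycenter $0$, and
\begin{equation}\label{sigma}
\sum_m w(m)^{n/(n+1)}=\Sigma^{1/(n+1)}.
\end{equation}
Choose a generic $s$ so close to the linear part of $y$ that, on $A_t$, $s(m)\ge s(m')$ implies $y(m)\ge y(m')$. Transport $w$ by $\lambda_t$ to the down-set $\Gamma=\lambda_t(A_t)$. By (a), $w$ is nondecreasing on $\Gamma$. By (c),
\begin{equation}\label{mean}
\sum_{\iota\in\Gamma}w(\iota)\,|\iota|\le nt.
\end{equation}

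We decompose $\Gamma$ along random chains $\iota_0\le\iota_1\le\cdots$ with $|\iota_r|=r$. Start at $(j,0)$ with $j$ uniform. Move from $(j,\alpha)$ to $(j,\alpha+e_i)$ with probability $(\alpha_i+1)/(|\alpha|+n)$; this is P\'olya's urn. Put $L_r=\binom{r+n-1}{n-1}$. Then $\iota_r$ is uniform on the $kL_r$ elements of size $r$. Indeed, by induction, a given $(j,\beta)$ of size $r\ge1$ has probability
$$\sum_i\frac{\beta_i}{(r+n-1)\,kL_{r-1}}=\frac1{kL_r}.$$
Since $\Gamma$ is a down-set, $\iota_r\in\Gamma$ exactly for $r\le\rho$, where $\rho\ge-1$ is a random integer. Thus, for any function $\varphi$ on $\Gamma$,
\begin{equation}\label{chain}
\sum_{\iota\in\Gamma}\varphi(\iota)=\E\sum_{r=0}^{\rho}kL_r\,\varphi(\iota_r).
\end{equation}
Chains with $\rho=-1$ contribute nothing, and we ignore them. For $\rho\ge0$,
$$\sum_{r\le\rho}L_r=B(\rho),\qquad \sum_{r\le\rho}rL_r=\frac{n\rho}{n+1}B(\rho).$$

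Let $W=\sum_{r\le\rho}kL_r\,w(\iota_r)$, so that $\E W=1$. Both $r$ and $w(\iota_r)$ are nondecreasing in $r$. Chebyshev's sum inequality therefore gives
$$\sum_{r\le\rho}kL_r\,w(\iota_r)\,r\ \ge\ \frac{n\rho}{n+1}\,W .$$
With \eqref{mean} and \eqref{chain}, this yields $\E[W\rho]\le(n+1)t$. The function $B^{1/n}$ is increasing and concave, being a multiple of a geometric mean of increasing affine functions. So Jensen's inequality gives
$$\E\big[W B(\rho)^{1/n}\big]\le B\big((n+1)t\big)^{1/n}.$$
On each chain, H\"older's inequality gives
$$\sum_{r\le\rho}kL_r\,w(\iota_r)^{\frac n{n+1}}\le W^{\frac n{n+1}}\big(kB(\rho)\big)^{\frac1{n+1}}
=k^{\frac1{n+1}}\big(WB(\rho)^{1/n}\big)^{\frac n{n+1}}.$$
Take expectations, and use \eqref{sigma}, \eqref{chain} and the concavity of $x^{n/(n+1)}$. We get $\Sigma\le k\,B((n+1)t)$, which proves (ii).

\subsection{The volume of the balanced slice}\label{slice}
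For large $t$, let $y_t$ be a function as in (ii). For some $\delta>0$, the set $A_t$ contains the points $\pm\lfloor\delta t\rfloor e_i$. Hence the normalized functions $x\mapsto y_t(tx)$ have bounded coefficients. Along a sequence $t\to\infty$ they converge to a normalized $y$, which is nonnegative on $K$ and so positive on $\inte K$. Divide (ii) by $t^n$ and take Riemann sums over compact subsets of $\inte K$. This gives
$$J:=\int_K y^{-n}\,dx\le \frac{k(n+1)^n}{n!}.$$

Put $V=\vol(K_c)$ and $g=y_c^{-n-2}$. By \eqref{vol} and \eqref{crit} in the appendix, $V=\int_K gy_c$ and $\int_K g(x)\,x\,dx=0$. Therefore $\int_K g=\int_K gy=V$. Now apply H\"older's inequality to the identity
$$y_c^{-n-1}=(gy)^{\frac n{n+2}}\;g^{\frac1{n+2}}\;(y^{-n})^{\frac1{n+2}}.$$
We obtain $V\le V^{\frac{n+1}{n+2}}J^{\frac1{n+2}}$, so
\begin{equation}\label{first}
\vol(K_c)\le J\le \frac{k(n+1)^n}{n!}.
\end{equation}

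Suppose that $k=1$ and $\vol(K_c)=(n+1)^n/n!$. Then H\"older's inequality is an equality, so $gy$, $g$ and $y^{-n}$ are proportional. This forces $y=y_c=1$. Thus $K=K_c$ is balanced, and $K\cong S_n$ by \cite{Liu}. Conversely, $S_n$ is balanced and has this volume.

\subsection{The asymmetry}\label{asym}
For a linear $s\ne0$, let
$$u=\frac{s-\min_Ks}{\max_Ks-\min_Ks},$$
so that $0\le u\le1$ on $K$. The minimum of $u(0)$ over all $s$ is $1/a(K)$. Fix $0<\varepsilon<1$, and choose a generic $s$ with $\gamma:=u(0)\le 1/a(K)+\varepsilon$. Extend $u$ to the linear function $U(x,t)=t\,u(x/t)$, which is nonnegative on $C$. Choose an integer $Q\ge1$ and $v\in A_Q$ with $U(v,Q)\ge(1-\varepsilon)Q$.

Apply Proposition \ref{label} to $s$, using only integers $t\ge1$. Fix $\iota\in I$. When $\iota=\lambda_t(m)$ for some $m\in A_t$, put $U_t=U(m,t)\ge0$. By (b), if $U_t$ is defined, then so is $U_{t+Q}$, and
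$$U_{t+Q}\ge U_t+(1-\varepsilon)Q.$$
Sum over each residue class of $t$ modulo $Q$. For $\delta>0$ we get
$$\sum_t e^{-\delta U_t/\gamma}\le\frac{Q}{1-e^{-\delta(1-\varepsilon)Q/\gamma}}.$$

Consider the linear function $\xi(x,t)=nt+\ell(x)+U(x,t)/\gamma$. It satisfies $\xi(0,1)=n+1$. By (c), $\xi(m,t)\ge|\lambda_t(m)|+U(m,t)/\gamma$ for $m\in A_t$. Grouping the lattice points of $C$ by their labels gives
$$\sum_{t\ge1}\sum_{m\in A_t}e^{-\delta\xi(m,t)}\le\frac{k}{(1-e^{-\delta})^n}\cdot\frac{Q}{1-e^{-\delta(1-\varepsilon)Q/\gamma}}.$$
Multiply by $\delta^{n+1}$ and let $\delta\to0$. Then
$$\int_Ce^{-\xi}\le\frac{k\gamma}{1-\varepsilon}.$$
Since the integral is finite, $\xi$ is positive on $C\setminus\{0\}$. So $y=\xi(\cdot,1)/(n+1)$ is normalized and positive on $K$. By \eqref{vol},
$$n!\,\vol(K_c)\le n!\,\vol(K_y)=(n+1)^{n+1}\int_Ce^{-\xi}.$$
Letting $\varepsilon\to0$ gives $n!\vol(K_c)\le k(n+1)^{n+1}/a(K)$. Together with \eqref{first}, this proves (i).

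\section{Vanishing orders on the torus}

This section proves Proposition \ref{label}. Let $T=(\C^*)^n$, and let $\mathbb D\subset\C$ be the unit disc. The $k$ monomials $z^m$ with $m\in\inte K\cap\Z^n$ are linearly independent functions on $T$. So we may fix points $p_1,\dots,p_k\in T$ such that the $k\times k$ matrix $(p_j^m)$ is invertible. For a Laurent polynomial $f\ne0$, let $\ord f$ be the least of its multiplicities at $p_1,\dots,p_k$.

We use the following form of the extension theorem.

\begin{theorem}[Ohsawa--Takegoshi \cite{OT}]\label{OT}
Let $\Omega\subset\mathbb D\times\C^n$ be a pseudoconvex domain, and let $\psi$ be plurisubharmonic on $\Omega$. Every holomorphic function on $\Omega\cap(\{0\}\times\C^n)$ which is square integrable for the weight $e^{-\psi}$ extends to a holomorphic function on $\Omega$ which is square integrable for $e^{-\psi}$.
\end{theorem}

The next lemma is the only place where the lattice points of $K$ are used. Its proof is modelled on the semicontinuity argument of Demailly and Koll\'ar \cite{DK}, and it takes the place of the convexity argument in \cite{OAI1}.

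\begin{lemma}\label{key}
Let $f$ be a Laurent polynomial whose Newton polytope lies in $tK$ and has the origin as a vertex. Then $\ord f\le nt$.
\end{lemma}

\begin{proof}
Suppose that $\mu=\ord f>nt$. Put $c=n/\mu$ and $\varepsilon=1-ct>0$. Choose $\zeta\in\Z^n$ with $\langle\zeta,m\rangle>0$ for every nonzero exponent $m$ of $f$. Then
$$f_\tau(z)=f(\tau^{\zeta_1}z_1,\dots,\tau^{\zeta_n}z_n)$$
extends holomorphically to $\mathbb D\times T$, and $f_0$ is a nonzero constant.

Write $x=(\log|z_1|^2,\dots,\log|z_n|^2)$, and let $h$ be the support function of $K$. The function
$$\psi(\tau,z)=c\log|f_\tau(z)|^2+\varepsilon h(x)$$
is plurisubharmonic. Since $\log|f_\tau|^2\le t\,h(x)+O(1)$, we have $\psi\le h(x)+O(1)$. We integrate on $T$ against Haar measure. Its density is $\prod|z_i|^{-2}$, which can be absorbed in the weight as a pluriharmonic term.

Because $0\in\inte K$, the function $e^{-\psi(0,\cdot)}$ is integrable. By Theorem \ref{OT}, there is a holomorphic function $F(\tau,z)=\sum_mF_m(\tau)z^m$ on $\mathbb D\times T$ with $F(0,\cdot)=1$ and $\int|F|^2e^{-\psi}<\infty$. For almost every $\tau\ne0$, the integral over $\{\tau\}\times T$ is finite. Fix such a $\tau$.

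Parseval's formula gives
$$\sum_m|F_m(\tau)|^2\int_{\R^n}e^{\langle m,x\rangle-h(x)}\,dx<\infty.$$
The integral here diverges unless $m\in\inte K$. So $F(\tau,\cdot)$ involves only the $k$ monomials with $m\in\inte K$.

Next, $f_\tau$ has multiplicity at least $\mu$ at each point $\tau^{-\zeta}p_j$. Near such a point, $e^{-\psi}$ is at least a constant times the distance to the power $-2n$, which is not integrable. So $F(\tau,\tau^{-\zeta}p_j)=0$ for every $j$. By the choice of the $p_j$, this forces $F(\tau,\cdot)=0$.

This holds for almost every $\tau$, so $F=0$. That contradicts $F(0,\cdot)=1$.
\end{proof}

The labels are leading Taylor exponents, as in the theory of Okounkov bodies and their concave transforms \cite{LMu,WN}. Expand $f$ at $p_j$ in the coordinates $\log(z_i/p_{j,i})$. The Taylor coefficients at all $k$ points are indexed by $I$. Order $I$ totally: first by $|\alpha|$, then by $j$, then lexicographically in $\alpha$. Let $\ini(f)$ be the first index with a nonzero coefficient, so that $|\ini(f)|=\ord f$. For a finite set $A\subset\Z^n$, put
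$$\Gamma(A)=\{\ini(f): f\ne0\text{ has all its exponents in }A\}.$$

\begin{lemma}\label{gamma}
The set $\Gamma(A)$ is a down-set with $\#A$ elements. It increases with $A$, and $\Gamma(A+v)=\Gamma(A)$ for $v\in\Z^n$.
\end{lemma}

\begin{proof}
The cardinality follows from Gaussian elimination, and monotonicity is clear. Multiplication by $z^v$ rescales the lowest homogeneous part of $f$ at each $p_j$ by a nonzero constant, so it preserves $\ini(f)$. Finally, suppose $\ini(f)=(j,\alpha)$ with $\alpha_i\ge1$. Then $z_i\partial f/\partial z_i$ has its exponents in $A$. Its first index is $(j,\alpha-e_i)$, because adding $e_i$ preserves the total order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{label}]
For $m\in A_t$, let
$$A_{t,m}=\{m'\in A_t: s(m')\ge s(m)\}.$$
Define $\lambda_t(m)$ to be the unique element of $\Gamma(A_{t,m})\setminus\Gamma(A_{t,m}\setminus\{m\})$. Since $s$ is generic, $\lambda_t$ is injective and maps $A_{t,m}$ onto $\Gamma(A_{t,m})$ for every $m$. These sets are down-sets, which gives (a). For (b), note that $A_{t,m}+v\subset A_{t+Q,\,m+v}$, and apply Lemma \ref{gamma}.

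For (c), choose $f_{t,m}$ with exponents in $A_{t,m}$ and $\ini(f_{t,m})=\lambda_t(m)$. The coefficient of $z^m$ in $f_{t,m}$ is nonzero, so $m$ is the unique exponent at which $s$ is smallest.

Take finitely many pairs $(t_i,m_i)$ with $m_i\in A_{t_i}$, and positive integers $c_i$ with $\sum c_im_i=0$. The product $f=\prod f_{t_i,m_i}^{c_i}$ has its Newton polytope in $(\sum c_it_i)K$. On that polytope $s$ is smallest only at the origin, so the origin is a vertex. Also $\ord f\ge\sum c_i|\lambda_{t_i}(m_i)|$. Lemma \ref{key} gives
\begin{equation}\label{comb}
\sum_ic_i\big(|\lambda_{t_i}(m_i)|-nt_i\big)\le0.
\end{equation}
The equation $\sum c_im_i=0$ has integer coefficients. By homogeneity and density, \eqref{comb} therefore holds for all real $c_i\ge0$ satisfying it.

For $x\in\R^n$, let $\phi(x)$ be the supremum of the left side of \eqref{comb} over all finite families with $c_i\ge0$ and $\sum c_im_i=x$. Such families exist, since the sets $A_t$ exhaust $\Z^n$. The function $\phi$ is superadditive and positively homogeneous, and $\phi(0)=0$ by \eqref{comb}. Hence $\phi(x)\le-\phi(-x)<\infty$. A finite concave homogeneous function has a linear majorant $\ell$, and this $\ell$ satisfies (c).
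\end{proof}

\section{Polar volumes}

We quote Mahler's inequality in the following form.

\begin{theorem}[OpenAI \cite{OAI2}]\label{mahler}
For every convex body $L\subset\R^n$ and every $z\in\inte L$,
$$\vol(L)\,\vol\big((L-z)^\circ\big)\ge\frac{(n+1)^{n+1}}{(n!)^2}.$$
\end{theorem}

\begin{proof}[Proof of Main Theorem \ref{main2}]
By \eqref{polar}, $K_c$ is the polar of a translate of $K^\circ$. Theorem \ref{mahler} and Main Theorem \ref{main1}(i) give
$$n!\,\vol(K^\circ)\ge\frac{(n+1)^{n+1}}{n!\,\vol(K_c)}\ge\frac{\max\{n+1,\,a(K)\}}{k}.$$
If $k=1$ and $n!\vol(K^\circ)=n+1$, then $\vol(K_c)=(n+1)^n/n!$, so $K\cong S_n$. Conversely, $S_n^\circ=\conv(-e_1,\dots,-e_n,\,e_1+\dots+e_n)$ has volume $(n+1)/n!$.
\end{proof}

\begin{example}\label{ex}
Let $K$ be a simplex in which the origin has barycentric coordinates $\beta_0\le\dots\le\beta_n$. Then
$$a(K)=1/\beta_0,\qquad (n!)^2\vol(K)\vol(K^\circ)=\frac1{\beta_0\cdots\beta_n},$$
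and Theorem \ref{mahler} is an equality for the pair $K^\circ$, $K_c$. So Main Theorem \ref{main1}(i) and Main Theorem \ref{main2} both say that $n!\vol(K)\le k/(\beta_1\cdots\beta_n)$.

Let $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$ be Sylvester's numbers, and put $R=s_n-1$. The simplex of Zaks, Perles and Wills \cite{ZPW},
$$K=\conv\big(0,\,s_1e_1,\dots,s_{n-1}e_{n-1},\,(k+1)Re_n\big)-(1,\dots,1),$$
has $k$ interior lattice points, and $n!\vol(K)=(k+1)R^2$. The barycentric coordinates of the origin are
$$\frac1{s_1},\ \dots,\ \frac1{s_{n-1}},\ \frac{k}{(k+1)R},\ \frac1{(k+1)R}.$$
The $n$ largest have product $k/((k+1)R^2)$, so equality holds.
\end{example}

\begin{corollary}
\textup{(i)} Let $X$ be a toric Fano $n$-fold with canonical singularities, and let $\alpha(X)$ be its global log canonical threshold. Then
$$(-K_X)^n\ge\max\{n+1,\,1/\alpha(X)\}.$$
The value $n+1$ is attained only by the hypersurface $x_0\cdots x_n=x_{n+1}^{n+1}$ in $\mathbb P^{n+1}$.

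\textup{(ii)} A flat Finsler $n$-torus, not necessarily reversible, has Holmes--Thompson volume at least $\frac{n+1}{n!\,\omega_n}\,\mathrm{sys}^n$. Here $\mathrm{sys}$ is the systole and $\omega_n$ is the volume of the Euclidean unit ball. The constant is sharp.
\end{corollary}

\begin{proof}
For (i), let $K$ be the convex hull of the primitive ray generators of the fan. Then $k=1$, $(-K_X)^n=n!\vol(K^\circ)$, and $\alpha(X)=1/a(K)$ by \cite[\S7]{BJ}. The case $K\cong S_n$ gives the stated hypersurface. For (ii), scale so that $\mathrm{sys}=1$, and let $K$ be the unit ball of the norm. Then $k=1$, and the volume is $\vol(K^\circ)/\omega_n$.
\end{proof}

A second use of the cone gives a translation invariant statement. Let $M_d$ be the infimum of $\vol(Z)\vol(Z^\circ)$ over origin-symmetric convex bodies $Z\subset\R^d$, and put
$$\kappa_n=(n+1)!\,M_{n+1}/4^{n+1}.$$
The symmetric Mahler inequality is the statement $\kappa_n=1$. To our knowledge it too has been announced by OpenAI, but we keep $\kappa_n$ in the statement. Kuperberg \cite{Kup} proved $\kappa_n\ge(\pi/4)^n$.

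For a convex body $L$, let $W_1\le\dots\le W_n$ be the successive minima of $(L-L)^\circ$ with respect to $\Z^n$. Thus $W_1$ is the lattice width of $L$.

\begin{theorem}\label{makai}
Every convex body $L\subset\R^n$ satisfies
$$\vol(L)\vol\big((L-L)^\circ\big)\ge\kappa_n\frac{n+1}{n!},\qquad
\vol(L)\ge\kappa_n\frac{n+1}{2^n\,n!}\,W_1\cdots W_n.$$
\end{theorem}

\begin{proof}
Let $Z=\conv(L\times\{1\},\,-L\times\{-1\})$, a symmetric body in $\R^{n+1}$. Let $h$ be the support function of $L$. The fiber of $Z^\circ$ over $x\in\R^n$ is given by $h(-x)-1\le r\le1-h(x)$. Hence
$$\vol(Z^\circ)=\int_{\R^n}\big(2-h(x)-h(-x)\big)_+\,dx=\frac{2^{n+1}}{n+1}\vol\big((L-L)^\circ\big).$$

Next we recall why $\vol(Z)\le\frac{2^{n+1}}{n+1}\vol(L)$, an inequality of Rogers and Shephard \cite{RS}. Let $C_L$ be the cone over $L\times\{1\}$, let $\eta$ be the last coordinate, and put $\chi=\int_{C_L}e^{-\eta}=n!\vol(L)$. Each $z\in\R^{n+1}$ can be written as $b-b'$ with $b,b'\in C_L$ and $\eta(b)+\eta(b')=\|z\|_Z$. The pairs $(b+c,b'+c)$ with $c\in C_L$ have the same difference. Integrating $e^{-\eta(b)-\eta(b')}$ over $C_L\times C_L$, first along the fibers of the difference map, gives
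$$\chi^2\ge\int_{\R^{n+1}}e^{-\|z\|_Z}dz\int_{C_L}e^{-2\eta}=(n+1)!\,\vol(Z)\,\frac{\chi}{2^{n+1}}.$$

The first claim now follows from $\vol(Z)\vol(Z^\circ)\ge M_{n+1}$. The second follows from the first and Minkowski's second theorem, $W_1\cdots W_n\vol((L-L)^\circ)\le2^n$.
\end{proof}

\begin{remark}
With $\kappa_n=1$, the first inequality is the conjecture attributed to Eggleston \cite{Egg}. The second contains Makai's conjecture $\vol(L)\ge(n+1)W_1^n/(2^nn!)$ \cite{Mak}, in the stronger form proved for $n=2$ by Henk and Xue \cite{HX}. The usual argument applies Mahler's inequality to $L-L$ and loses a factor of order $\sqrt n$. We do not know a reference for the sharp deduction above.

If $k=1$, then $K^\circ$ has lattice width at least $2$. So $\kappa_n=1$ gives a second proof of $\vol(K^\circ)\ge(n+1)/n!$. That proof does not give the bound by $a(K)$.
\end{remark}

\section{Appendix: the canonical slice}

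Let $y(x)=1+\langle\sigma,x\rangle$. It is positive on $K$ exactly when $-\sigma\in\inte K^\circ$. Let $\xi(x,t)=t+\langle\sigma,x\rangle$ be its linear extension to $C$. The map $x\mapsto x/y(x)$ has Jacobian $y^{-n-1}$, so
\begin{equation}\label{vol}
n!\,\vol(K_y)=n!\int_Ky^{-n-1}\,dx=\int_Ce^{-\xi}.
\end{equation}
Moreover, $\langle b,x\rangle\le y(x)$ is equivalent to $\langle b-\sigma,x\rangle\le1$. Hence
\begin{equation}\label{polar}
K_y=(K^\circ+\sigma)^\circ.
\end{equation}
The function $\sigma\mapsto\vol(K_y)$ is strictly convex, and it tends to infinity at the boundary of its domain. So it has a unique minimizer $\sigma_c$, and $-\sigma_c$ is the Santal\'o point of $K^\circ$. Differentiating \eqref{vol} at the minimizer gives
\begin{equation}\label{crit}
\int_Ky_c(x)^{-n-2}\,x\,dx=0,
\end{equation}
which says that $K_c$ is balanced.

When $K$ is reflexive, $C$ is the moment cone of a Gorenstein toric singularity, and \eqref{vol} is the volume functional of Martelli, Sparks and Yau \cite{MSY}. The minimizer is, up to scale, the Reeb vector of the Ricci-flat K\"ahler cone metric. This metric was constructed by Futaki, Ono and Wang \cite{FOW} for smooth links, and by Berman \cite{Ber} in general. The minimizer is the direction $\xi_c$ of \cite{LM}. Our proofs use only \eqref{vol}--\eqref{crit}, and not the metric.

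\end{document}
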